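\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title{Tractable and intractable evolutionary models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Edge invariants determine a generic phylogenetic tree from the exact distribution at its leaves. We ask for which models a tree that is determined by polynomially many sites can also be found in polynomial time. Branch lengths are arbitrary and rates may change from edge to edge. For the Jukes-Cantor, Kimura 2-parameter, HKY and Tamura-Nei models the answer is positive, and the whole distribution can be learned from pairs of leaves. For the Kimura 3-parameter model the problem is at least as hard as learning parity with noise. More generally, assuming the hardness of noisy parity over prime fields, a reversible group-based model is tractable if and only if its group has prime order or is $\ZZ_4$. We also answer a question of Mossel and Roch on nonsingular phylogenies.
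\end{abstract}

\maketitle

\section{Introduction}

Phylogenetic invariants were introduced as a means of inferring a tree from an alignment of DNA sequences. Casanellas and Fern\'andez-S\'anchez \cite{CF} identified the invariants that matter for this purpose: under any equivariant model, the rank conditions attached to the edges decide which tree produced a generic distribution. An alignment, however, is only a sample from this distribution, the parameters may be very close to degenerate ones, and a tree with $n$ leaves has exponentially many edge invariants. This leaves the following problem. \emph{If the data contain enough information to determine the tree, can the tree be found efficiently?}

Let us make the problem precise. We say that a distribution on a trivalent tree $T$ is \emph{$\delta$-resolved} if it lies at total variation distance at least $\delta$ from every distribution of the model on every other trivalent tree. In this case $O(\delta^{-2}n\log (n/\delta))$ sites determine $T$. In the opposite case, no method can tell the distribution from some competitor with $o(1/\delta)$ sites. We call a model \emph{tractable} if the tree of every $\delta$-resolved distribution can be found in time polynomial in $n$ and $1/\delta$. As usual in the theory of invariants, each edge has its own parameters.

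The fast converging methods that began with \cite{ESSW} recover the tree under bounds on the branch lengths and the depth. Without such bounds, the methods of \cite{M,DMR} return a forest made of the edges that distances can see, which does not exclude that other statistics see much more. Maximum likelihood is NP-hard \cite{CT,R}, but this concerns arbitrary alignments rather than samples from the model. A complete answer is known for two states. Cryan, Goldberg and Goldberg \cite{CGG} learn any two-state tree in total variation in polynomial time, and \cite{CDDK} gives much better bounds in the symmetric case. For more states, Mossel and Roch \cite{MR} learn trees whose transition matrices have determinants bounded below by a constant and not too close to $1$. Adapting \cite{KMRRSS}, they also encode noisy parity in a four-state hidden Markov model with singular matrices. That reduction uses the freedom of the general Markov model, and it concerns the distribution on a known tree, not the topology.

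Our main result solves the problem for all reversible group-based models in continuous time, and for the other usual submodels of the Tamura-Nei model (see Theorems \ref{easy} and \ref{hard}).

\begin{main}
{\rm (a)} The Jukes-Cantor, Kimura 2-parameter, HKY and Tamura-Nei models are tractable, and so are the group-based models of $\ZZ_4$ and of all groups of prime order. For arbitrary parameters, the pair frequencies in ${\rm poly}(n/\varepsilon)$ sites yield in polynomial time a tree and rates whose distribution is within $\varepsilon$ of the true one.

{\rm (b)} The group-based model of any other nontrivial finite abelian group, in particular the Kimura 3-parameter model, has $1/n$-resolved distributions on different trees whose marginals on any $n^{1/8}$ leaves agree up to $\exp(-n^{1/8})$. These models are not tractable, unless parity with noise over some prime field can be learned in polynomial time.
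\end{main}

Thus the boundary passes between the two models of Kimura. In the examples of part (b) every wrong tree violates an edge invariant by an amount that polynomially many sites detect. The difficulty is to find that invariant.

The same examples have a further consequence. Mossel and Roch asked whether their theorem holds on general trees when the determinants are only $\Omega(n^{-c})$ or $\Omega(\log^{-c}n)$ \cite[Section 4]{MR}. Under the noisy parity assumption, we show that it fails for every efficiently computable lower bound tending to zero (Corollary \ref{det}).

The paper is organized as follows. Section 2 fixes the notation and introduces \emph{nested models}, a class that covers all the models in (a). In section 3 we show that the distribution of a nested model is essentially determined by a bounded number of weighted forests. In section 4 we estimate these forests and fit them into one tree. Section 5 proves (b), and section 6 goes through the standard models.

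\section{Preliminaries}

Unless otherwise stated, trees are trivalent with leaf set $[n]=\{1,\dots,n\}$, $n\geq4$. The \emph{span} of a set of leaves is the smallest subtree containing it. A bipartition of a set $C$ of leaves has two nonempty parts. It is a \emph{split of $T|C$} if some edge of $T$ induces it. We use Buneman's theorem \cite{B71}: a labelled tree is determined by its splits and can be built from them in polynomial time, and the splits of a trivalent tree form a maximal compatible family. Total variation distance is written $\|P-P'\|$.

\begin{defn}
A \emph{model} $\M$ consists of a finite set $B$, a positive distribution $\pi$ on $B$ and finitely many $\pi$-reversible rate matrices $Q_i$. A \emph{presentation} of a tree $T$ is a family of numbers $t_i(e)\geq0$. It defines a Markov process on $T$ with root distribution $\pi$ and transition matrix $\exp(\sum_i t_i(e)Q_i)$ on the edge $e$. By reversibility the position of the root is irrelevant. The set of resulting distributions of the leaf states $(X_1,\dots,X_n)$ is denoted by $\M(T)$. A \emph{site} is a sample from such a distribution.
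\end{defn}

The model is fixed and known, and $K$ denotes a large constant that depends only on it and may change from line to line. In running times we count arithmetic operations and logarithms. For two rate matrices we have
\begin{equation}\label{lip}
\|e^Q-e^{Q'}\|_\infty\leq\|Q-Q'\|_\infty ,
\end{equation}
since $e^Q-e^{Q'}=\int_0^1e^{rQ}(Q-Q')e^{(1-r)Q'}dr$. Hence changing the parameters by a total amount $r$ moves the distribution by at most $Kr$.

\begin{defn}
A distribution $P\in\M(T)$ is \emph{$\delta$-resolved} if $\|P-P'\|\geq\delta$ for all $T'\neq T$ and $P'\in\M(T')$. The model is \emph{tractable} if some algorithm, given $\delta$ and independent sites from any $\delta$-resolved $P\in\M(T)$, returns $T$ with probability at least $2/3$ in time polynomial in $n/\delta$.
\end{defn}

\begin{rem}\label{info}
If time is not counted, $O(\delta^{-2}n\log(n/\delta))$ sites always suffice. Indeed, a $\delta/(20n)$-net of the set of transition matrices gives a $\delta/10$-net of $\bigcup_T\M(T)$ with $(n/\delta)^{O(n)}$ elements. With that many sites, the minimum distance estimate \cite[Chapter 6]{DL} selects an element at distance less than $\delta$ from $P$ with probability at least $2/3$. Its tree must be $T$.
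\end{rem}

\subsection{Group-based models}
Let $H$ be a nontrivial finite abelian group. For $h\neq0$, let $Q_h$ be the rate matrix on $H$ that adds $h$ at rate $1$ and adds $-h$ at rate $1$. The \emph{group-based model of $H$} has $B=H$, uniform $\pi$ and the matrices $Q_h=Q_{-h}$. Their nonnegative combinations are all the reversible rate matrices that are equivariant under translations. Along each edge the state receives an independent symmetric increment. A character $\chi$ is an eigenvector of $Q_h$ with eigenvalue $2\,{\rm Re}\,\chi(h)-2$.

\subsection{Nested models}
A \emph{hierarchy} is a family $\HH$ of subsets of $B$ with at least two elements, called \emph{nodes}, such that $B\in\HH$ and any two nodes are nested or disjoint. The \emph{children} of a node $b$ are its maximal proper subsets that are nodes or singletons. They partition $b$, and $\pi$ induces a distribution $\pi_b$ on them.

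\begin{defn}
A model is \emph{nested} if there is a hierarchy with the following properties. Each index $i$ has a node $b(i)$ and an irreducible $\pi_{b(i)}$-reversible rate matrix $R_i$ on the children of $b(i)$ such that
\[Q_i(x,y)=R_i(c,c')\,\pi(y)/\pi(c')\]
when $x$ and $y$ lie in different children $c$ and $c'$ of $b(i)$. The other off-diagonal entries of $Q_i$ vanish. Moreover, either every node has exactly one index, or $\HH=\{B\}$ and the $R_i$ commute and are linearly independent.
\end{defn}

For leaves $u,v$, let $t_i(u,v)$ be the sum of $t_i(e)$ along the path from $u$ to $v$. Each node has its own distance
\[d_b=\sum_{i:\ b(i)\supseteq b}t_i .\]
Notice that $d_c\geq d_b$ if $c\subseteq b$. The ratio of these two distances can be arbitrarily large.

\subsection{Parity with noise}
Let $p$ be prime, $\theta>0$ and $s\in\FF_p^d$. A \emph{noisy parity sample} is a pair $(a,\langle a,s\rangle+\nu)$. Here $a\in\FF_p^d$ is uniform, and $\nu$ is independent of $a$, set to $0$ with probability $e^{-\theta}$ and drawn uniformly otherwise. The assumption ${\rm LPN}(p)$ states that, for some $\theta$, no randomized algorithm running in time polynomial in $d$ distinguishes such samples, for uniform $s$, from uniform pairs with non-negligible advantage. This is the usual decisional form of the hardness of learning parity with noise; see \cite{BFKL} for $p=2$.

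\section{The distribution of a nested model}

In this section $\M$ is nested. A \emph{system} $\Pi$ consists of a partition $\Pi_b$ of $[n]$ for each node $b$, such that $\Pi_c$ refines $\Pi_b$ whenever $c\subseteq b$. A tree \emph{carries} $\Pi$ if, for each $b$, the spans of the blocks of $\Pi_b$ are pairwise vertex-disjoint. An edge in none of these spans is \emph{$b$-free}.

\begin{defn}
A presentation of a tree carrying $\Pi$ is \emph{$D$-adapted} to $\Pi$ if, for every $b$, any two leaves separated by a $b$-free edge satisfy $d_b(u,v)>D$. For an index $i$ and a bipartition $\sigma$ of a block of $\Pi_{b(i)}$, the \emph{weight} $w(i,\sigma)$ is the sum of $t_i(e)$ over the edges that induce $\sigma$ on that block.
\end{defn}

The aim of this section is the following comparison, in which the two trees may be very different.

\begin{prop}\label{compare}
Let two presentations, on any two trees, be $D$-adapted to the same system. If $P,P'$ are their distributions and $w,w'$ their weights, then
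\[\|P-P'\|\leq Kn^2e^{-D/K}+K\sum_{i,\sigma}|w(i,\sigma)-w'(i,\sigma)|.\]
\end{prop}

For the proof we enlarge the state space. A \emph{lifted state} is a vector $y=(y_b)_{b\in\HH}$, where $y_b$ is a child of $b$. Following these choices down from the node $B$ gives an element of $B$. To \emph{redraw} a coordinate $y_c$ is to replace it by an independent sample from $\pi_c$. We regard each edge $e$ as a unit time interval during which $y_b$ jumps with rate matrix $\sum_{b(i)=b}t_i(e)R_i$. At each such \emph{$b$-jump}, all the coordinates $y_c$ with $c\subsetneq b$ are redrawn. A redraw does not count as a jump.

This process is reversible for $\bigotimes_b\pi_b$. A $b$-jump changes the associated element of $B$ only if that element lies in $b$, and then it does so at the rates prescribed by the $Q_i$. So the lifted process projects to the original one.

A \emph{$b$-cut} at a point of an edge redraws all the coordinates $y_c$ with $c\subseteq b$. This operation is also reversible, so the root may still be moved freely after cuts have been inserted.

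\begin{lem}\label{cut}
Suppose that $d_b(u,v)>D$ for all leaves $u,v$ separated by an edge $e$. Then a $b$-cut can be inserted on $e$ so that the distribution at the leaves changes by at most $Kne^{-D/K}$. This holds whatever cuts are already present.
\end{lem}

\begin{proof}
Consider the nearest leaf on each side of $e$. Their distance exceeds $D$, so $e$ has an endpoint $z$ such that every leaf reached from $z$ through $e$ is at $d_b$-distance more than $D/2$ from $z$. Root the tree at $z$ and insert the cut at the beginning of $e$. We have to couple two copies of the process, on $e$ and beyond it, whose initial states agree at all the nodes not contained in $b$.

The coordinates of those nodes move together in the two copies. The redraws caused by cuts, or by jumps at nodes strictly containing $b$, use the same values in both. While the copies differ at $b$, the coordinates at nodes contained in $b$ otherwise move independently. Once they agree at $b$, the $b$-jumps and the redraws they cause are also common. Once they agree everywhere, they stay equal. This coupling is a Markov process, and we run it down the tree.

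We claim that on any stretch of a path with $d_b$-length $1$ the copies merge with probability at least some $\gamma>0$ that depends only on the model. A jump at a node strictly containing $b$ merges them, and so does a cut that affects $y_b$. If the nodes strictly containing $b$ contribute at least $1/2$ to the length, such a jump has probability bounded below, because the diagonal entries of every $R_i$ are negative. Otherwise $b$ contributes at least $1/2$, and we may condition on the absence of these jumps and assume that there is no such cut. Take two consecutive pieces to each of which $b$ contributes $1/4$. The matrices $\exp(\sum_{b(i)=b}r_iR_i)$ with $r_i\geq0$ and $\sum r_i=1/4$ have entries bounded below, by irreducibility and compactness. Hence the two values of $y_b$ meet on the first piece with probability bounded below. With probability bounded below a $b$-jump then occurs on the second piece, and it merges the copies. This proves the claim.

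So the copies differ at a given leaf with probability at most $(1-\gamma)^{\lfloor D/2\rfloor}$. Summing over the leaves finishes the proof.
\end{proof}

\begin{lem}\label{weights}
Take a presentation of a tree carrying $\Pi$, and insert a $b$-cut on every $b$-free edge, for all $b$. The resulting distribution at the leaves depends only on $\Pi$ and the weights.
\end{lem}

\begin{proof}
If $\sigma$ is a split of $T|C$, the edges inducing it form a path $p_\sigma$. Let $J_b$ be the random set of splits $\sigma$ of blocks of $\Pi_b$ such that a jump at some node containing $b$ occurs on $p_\sigma$. Let $S_b$ consist of $J_b$ and the values of $y_b$ at the leaves.

Assume first that each node has one index. Expose the trajectories of the coordinates one at a time, each node after those that contain it. It suffices to show that the conditional law of $S_b$ depends only on $\Pi$, $w$ and $J_a$, where $a$ is the parent of $b$. For $b=B$ we read $J_a$ as empty.

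Given the earlier trajectories, $y_b$ is a stationary reversible Markov process on the tree. It is redrawn at the jumps of the nodes strictly containing $b$ and at the cuts of the nodes containing $b$. None of these cuts lies in the span of a block of $\Pi_b$, since $\Pi$ is a system. On the other hand, an edge leaving one of these spans is $b$-free, because the spans are vertex-disjoint. So the processes on different spans are independent, and we may consider one block $C$.

For $b(i)\supseteq b$, the sum of $t_i$ along $p_\sigma$ is the sum of $w(i,\sigma')$ over the $\sigma'$ that restrict to $\sigma$. If all these sums vanish, nothing happens to $y_b$ on $p_\sigma$ and we contract this path. The remaining splits are determined by $w$, and they determine the contracted tree. For each of them there are two cases. If $\sigma$ is the restriction of an element of $J_a$, the states at the ends of $p_\sigma$ are independent and $\sigma\in J_b$. Otherwise $y_b$ runs along $p_\sigma$ as the chain $R_i$ for time $w(i,\sigma)$, where $b(i)=b$, and $\sigma\in J_b$ exactly when this chain jumps. This describes the conditional law of $S_b$ as required.

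If $\HH=\{B\}$, only the values at the leaves are needed. The same argument applies, because commutativity makes the transition matrix of $p_\sigma$ equal to $\exp(\sum_iw(i,\sigma)R_i)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
In both trees, insert one at a time the cuts of Lemma \ref{weights}. There are $O(n)$ of them, so by Lemma \ref{cut} the total change is at most $Kn^2e^{-D/K}$. Next decrease the parameters until both families of weights equal $\min(w,w')$. This is possible because each $t_i(e)$ contributes to at most one weight. By (\ref{lip}) for the lifted process, it costs at most $K\sum|w-w'|$. By Lemma \ref{weights} the two distributions now coincide.
\end{proof}

\section{Reconstruction from pairs of leaves}

We can now state the positive half of our result.

\begin{thm}\label{easy}
For every nested model there are a constant $K$ and a deterministic algorithm with the following property. Let $0<\varepsilon<1$ and let $P\in\M(T)$ be arbitrary. Given the marginals of $P$ on all pairs of leaves up to an error $(\varepsilon/n)^K$, the algorithm returns in polynomial time a tree $\widehat T$ and a presentation whose distribution $\widehat P$ satisfies $\|P-\widehat P\|\leq\varepsilon$.
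\end{thm}

The first step is to estimate the weights. Grouping the leaves by a distance threshold goes back to \cite{CGG,M,DMR}, and the index used to recognize splits is Buneman's \cite{B71}.

\begin{lem}\label{estimate}
Let $D_0\geq1$ and $0<\zeta<1/(2|\HH|n^2)$. From the pair marginals of $P$, known up to $\zeta e^{-KD_0}$, one can compute in polynomial time
\begin{itemize}
\item[(i)] a number $D\in[D_0,D_0+1]$ and a system $\Pi$ to which the presentation of $P$ is $D$-adapted;
\item[(ii)] numbers $\widehat w(i,\sigma)\geq0$, which vanish unless $w(i,\sigma)>0$, such that $\sum|w-\widehat w|\leq Kn^3\zeta$.
\end{itemize}
\end{lem}

\begin{proof}
For each node $b$ choose a basis of the functions of mean zero on its children, consisting of common eigenvectors of the $R_i$ with $b(i)=b$. Regard each of them as a function $\phi$ on $B$ that vanishes outside $b$, scaled so that $\EE_\pi\phi^2=1$. If $b(i)$ does not contain $b$, then $\phi$ is constant on $b(i)$ and $Q_i\phi=0$. If a child $c$ of $b(i)$ contains $b$, then $Q_i\phi=R_i(c,c)\phi$. Therefore
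\begin{equation}\label{moment}
\EE\,\phi(X_u)\phi(X_v)=\exp\Big(-\sum_{b(i)\supseteq b}\lambda_{\phi,i}\,t_i(u,v)\Big),\qquad\lambda_{\phi,i}>0 .
\end{equation}
The exponents attached to the nodes containing $b$ determine linearly all the $t_i(u,v)$ with $b(i)\supseteq b$. This follows from triangularity, or from the linear independence of the $R_i$ if $\HH=\{B\}$.

Put $\lambda=\max\lambda_{\phi,i}$. Call a pair of leaves \emph{$b$-measured} if the estimates of all these moments are at least $\frac12e^{-\lambda(2D_0+2)}$. For $K$ large, every pair with $d_b\leq2D_0+2$ is $b$-measured. For every $b$-measured pair, taking logarithms gives $d_b$ and the $t_i$ with $b(i)\supseteq b$ up to $\zeta$.

There are fewer than $|\HH|n^2$ estimated distances, so we can choose $D\in[D_0,D_0+1]$ farther than $\zeta$ from all of them. Call a pair \emph{$b$-close} if $d_b\leq D$. By the choice of $D$, we know exactly which pairs are $b$-close. Let $\Pi_b$ be the partition into connected components of the graph of these pairs. The $\Pi_b$ form a system. The span of a block with at least two leaves is the union of the paths of its close pairs. If two such paths share a vertex, each has an end within $D/2$ of it, so they belong to the same block. Thus $T$ carries $\Pi$. A $b$-free edge separates no $b$-close pair, and (i) follows.

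Now fix $i$, put $b=b(i)$ and $t=t_i$, and let $C\in\Pi_b$. Write $1_e$ for the indicator of one side of the edge $e$, and define
\begin{align*}
\beta(uv,xy)&=\sum_et(e)\big(1_e(u)-1_e(v)\big)\big(1_e(x)-1_e(y)\big)\\
&=\tfrac12\big(t(u,y)+t(v,x)-t(u,x)-t(v,y)\big).
\end{align*}
Let $uv$ and $xy$ be $b$-close. If the four pairs in the last line are $b$-measured, we know $\beta(uv,xy)$ up to $2\zeta$. If not, one of them has $d_b>2D$, so the two paths are disjoint and $\beta(uv,xy)=0$. Any two leaves $u,v\in C$ are joined by a chain of fewer than $n$ close pairs, and $\beta$ is additive along chains in both arguments. Hence we know $t(u,v)=\beta(uv,uv)$ up to $\xi=2n^2\zeta$ for \emph{all} $u,v\in C$.

For a bipartition $\sigma=S\,|\,S'$ of $C$, let $\mu(\sigma)$ be the minimum of $\beta(uv,xy)$ over $u,x\in S$ and $v,y\in S'$. It can be estimated up to $2\xi$. If $\sigma$ is a split of $T|C$, then $\beta(uv,xy)$ is the $t$-length of the common part of two paths through $p_\sigma$, and $\mu(\sigma)=w(i,\sigma)$. Otherwise $\sigma$ is incompatible with some split of $T|C$. The two paths can then be chosen on opposite sides of that split, and $\mu(\sigma)\leq0$.

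For each $u,v\in C$, sort the leaves $x\in C$ by the estimate of $f(x)=t(u,x)-t(v,x)$. Take as candidates the bipartitions given by the initial segments. If $u,x\in S$ and $v,y\in S'$, then $f(y)-f(x)=2\beta(uv,xy)\geq2\mu(\sigma)$. So every split of weight more than $4\xi$ is a candidate. Let $\widehat w(i,\sigma)$ be the estimate of $\mu(\sigma)$ if $\sigma$ is a candidate and this estimate exceeds $2\xi$, and let it be $0$ otherwise. Then $\widehat w>0$ implies $w>0$, and $|w-\widehat w|\leq4\xi$ in all cases. For each $i$ at most $2n$ weights are nonzero, which gives (ii).
\end{proof}

We now have one forest for each node. The forests of two disjoint nodes may overlap in a complicated way, and they must be placed on a single tree. For this we use the relation between phylogenies and chordal graphs, and the following two results.

\begin{thm}[\cite{B74,G}]\label{chordal}
A graph is chordal if and only if it is the intersection graph of a family of subtrees of a tree. Such a family can be found in polynomial time.
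\end{thm}

\begin{thm}[\cite{MWW}]\label{colour}
For fixed $r$, one can decide in polynomial time whether a properly $r$-coloured graph can be made chordal by adding edges between vertices of different colours.
\end{thm}

When such a supergraph exists it can also be found: go through the possible edges and add each one for which the answer remains positive.

\begin{lem}\label{assemble}
Suppose we are given a system $\Pi$ and, for each $b$ and each $C\in\Pi_b$, a set of bipartitions of $C$. If some tree $T$ carries $\Pi$ and induces all these bipartitions, then a tree with the same properties can be found in polynomial time.
\end{lem}

\begin{proof}
For $C\in\Pi_b$, let $T_{b,C}$ be the tree, not necessarily trivalent, with leaf set $C$ whose splits are the given bipartitions and those that cut off one leaf. We define a graph $\Gamma$ with $3|\HH|$ colours. Its vertices are the vertices of the trees $T_{b,C}$, with colour $(b,1)$, the edges of these trees, with colour $(b,2)$, and the blocks $C\in\Pi_b$, with colour $(b,3)$. Each edge of $T_{b,C}$ is adjacent to its two endpoints. For each $u\in[n]$, the copies of $u$ in the trees $T_{b,C}$ and the blocks containing $u$ form a clique $\Gamma_u$. The colouring is proper.

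View $T$ as a topological tree. Assign to each block its span. Assign to each edge of $T_{b,C}$ a closed interval in the interior of an edge of $T$ inducing the same split of $C$. Assign to the vertices of $T_{b,C}$ the closures of the corresponding components of the rest of the span. Adjacent vertices of $\Gamma$ receive intersecting subtrees, and vertices of the same colour receive disjoint ones. By Theorem \ref{chordal}, $\Gamma$ has a properly coloured chordal supergraph.

Find such a supergraph $\Gamma'$ by Theorem \ref{colour} and represent it by subtrees of a tree. Pairwise intersecting subtrees have a common vertex, so we can attach a new leaf $u$ at a vertex common to the subtrees of $\Gamma_u$. The blocks of $\Pi_b$ have the same colour, hence their spans in the new tree are vertex-disjoint.

The subgraph of $\Gamma'$ on the colours $(b,1)$ and $(b,2)$ is chordal and bipartite, so it is a forest. Delete an edge $f$ of $T_{b,C}$, regarded as a vertex of $\Gamma$. The remaining vertices and edges of $T_{b,C}$ fall into two connected parts, and no edge of $\Gamma'$ joins them. The unions of their subtrees are therefore disjoint subtrees, and an edge between them induces the split of $f$.

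Finally, pass to the span of $[n]$, suppress the vertices of degree two and resolve those of degree more than three. These operations preserve both properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{easy}]
Apply Lemma \ref{estimate} with $D_0=K\log(n/\varepsilon)$ and $\zeta=\varepsilon/(Kn^3)$. The accuracy it requires is a fixed power of $\varepsilon/n$. The true tree carries $\Pi$ and induces every $\sigma$ with $\widehat w(i,\sigma)>0$, so Lemma \ref{assemble} provides a tree $\widehat T$ that does the same. For each such $(i,\sigma)$, choose one edge of $\widehat T$ inducing $\sigma$ and set its parameter $t_i$ equal to $\widehat w(i,\sigma)$. Put $t_i=D+1$ on every $b(i)$-free edge, and let all other parameters be zero. This presentation is $D$-adapted to $\Pi$ and has weights $\widehat w$. For $K$ large, Proposition \ref{compare} gives $\|P-\widehat P\|\leq\varepsilon$.
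\end{proof}

\begin{cor}\label{tractable}
Every nested model is tractable. Moreover, if the pair marginals of $P\in\M(T)$ and $P'\in\M(T')$ agree up to $\eta$, then $\|P-P'\|\leq2n\eta^{1/K}$.
\end{cor}

\begin{proof}
By Hoeffding's inequality, polynomially many sites give the pair marginals with the required accuracy. If $P$ is $\delta$-resolved and $\varepsilon=\delta/2$, then $\widehat T=T$. For the inequality, we may assume that $\varepsilon=n\eta^{1/K}$ lies in $(0,1)$. The exact marginals of $P$ are a valid input for both distributions, so the output is within $\varepsilon$ of both.
\end{proof}

For the symmetric two-state model, an inequality of this kind that is linear in $\eta$ was proved in \cite{CDDK}.

\section{Hidden edge invariants}

In this section $\M$ is the group-based model of a group $H$ that is not of prime order and is not $\ZZ_4$. Constants may depend on $H$ and on the noise level $\theta$.

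\begin{thm}\label{hard}
There is a prime $p$ dividing $|H|$ and, for infinitely many $n$, a family of $1/n$-resolved distributions with the following properties.
\begin{itemize}
\item[(i)] Two members on different trees have marginals within $\exp(-n^{1/8})$ of each other on every set of at most $n^{1/8}$ leaves.
\item[(ii)] No deterministic method recovers the tree of every member from $\exp(n^{1/8})$ adaptively chosen expectations of functions bounded by $1$, each given up to $\exp(-n^{1/8})$.
\item[(iii)] Under ${\rm LPN}(p)$, no polynomial time algorithm recovers the tree of every member from independent sites with probability $2/3$. In particular, $\M$ is not tractable.
\end{itemize}
\end{thm}

Statements (i) and (ii) are unconditional. By Remark \ref{info}, all these trees are determined by $O(n^3\log n)$ sites. The hypothesis on $H$ is used only in the next lemma.

\begin{lem}\label{group}
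There are a subgroup $L=\langle l\rangle$ of prime order $p$ and an element $g\notin L$ such that either $2g\notin L$ or $2g=2l=0$.
\end{lem}

\begin{proof}
Suppose that an odd prime $q$ divides $|H|$. Take $L$ of prime order dividing $|H|/q$, and $g$ whose class in $H/L$ has order $q$. If $H$ is a cyclic $2$-group, its order is at least $8$, and we take $l$ of order $2$ and a generator $g$. If $H$ is a noncyclic $2$-group, take two different elements of order $2$.
\end{proof}

In both cases, for every $r\in\FF_p$,
\begin{equation}\label{inj}
\text{reduction modulo $L$ is injective on the set }\{0,\ g+rl,\ -g-rl\}.
\end{equation}
So an observer who sees a slow random walk with steps $\pm(g+rl)$ only modulo $L$ can follow its displacement in $H$, provided that $r$ is known. We use this to encrypt the state at an interior vertex.

\subsection{The trees}
Let $m$ be large, and put $d=2m$, $N=m^5$ and $\kappa=m^{-4}$. Let $Q_L=\frac1{2p}\sum_{0\neq h\in L}Q_h$, which adds a uniform element of $L$ at rate $1$. We describe each edge by the rate matrix whose exponential it carries.

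Fix $s\in\FF_p^d$. An \emph{arm} has a path $v_0,\dots,v_{dN}$, its \emph{spine}, divided into $d$ segments of $N$ edges. The edges of the $i$-th segment have rate matrix $\kappa Q_{g+s_il}$. A leaf $x_k$ is attached to each $v_k$ by an edge with rate matrix $mQ_L$. One more leaf $z$ is attached to $v_{dN}$ by an edge with rate matrix $\theta Q_L$.

Let $\tau$ be a trivalent tree with $m$ leaves. Give its interior edges the rate matrix $Q_L/m$ and its terminal edges the rate matrix $\kappa Q_g$. Identify its $j$-th leaf with the vertex $v_0^j$ of a copy of the arm, where the superscript indicates the copy. We obtain a trivalent tree $T[\tau]$ with $n=2m^7+2m$ leaves and a distribution $P_{\tau,s}\in\M(T[\tau])$. These distributions form the family of Theorem \ref{hard}.

\begin{prop}\label{resolved}
For $m$ large, every $P_{\tau,s}$ is $1/n$-resolved.
\end{prop}

\begin{proof}
Write $P=P_{\tau,s}$, and let $P'\in\M(T')$ satisfy $\|P-P'\|<1/n$. We must show that $T'=T[\tau]$.

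Let $f,f'$ be functions of the leaf states on the two sides of an edge of $T'$, of modulus at most $1$. Assume that each is unchanged when the same element of $H$ is added to all its arguments. Under $P'$ they depend on the increments of disjoint sets of edges, so they are independent. These are the edge invariants of \cite{CF} for the block of the trivial character. It follows that
\begin{equation}\label{edge}
|\EE_Pff'-\EE_Pf\,\EE_Pf'|<6/n .
\end{equation}
On the other hand, let $uv\,|\,xy$ be a quartet of $T[\tau]$ and let $\chi$ be a character. For $f=\chi(X_u-X_x)$ and $f'=\chi(X_y-X_v)$ we have
\begin{equation}\label{cov}
\EE_Pff'-\EE_Pf\,\EE_Pf'=\Lambda_{\rm out}(1-\Lambda_{\rm in}^2),
\end{equation}
where $\Lambda_{\rm in}$ and $\Lambda_{\rm out}$ are the products of the $\chi$-eigenvalues of the transition matrices along the inner path and the four outer paths. If this number is at least $6/n$, then $T'$ cannot induce $ux\,|\,vy$. By symmetry it cannot induce $uy\,|\,vx$, so it induces $uv\,|\,xy$.

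\emph{The arms.} Take $\chi$ trivial on $L$ with $\chi(g)\neq1$. Its eigenvalue is $e^{-c\kappa}$, for a constant $c>0$, on the spines and the terminal edges of $\tau$, and it is $1$ elsewhere. For two arms $j,j'$, consider the sequence
\[z^j,\ x^j_{dN},\dots,x^j_0,\ x^{j'}_0,\dots,x^{j'}_{dN},\ z^{j'} .\]
For four consecutive terms, (\ref{cov}) is of order $\kappa$, which is much larger than $1/n$. The same holds for the quartets $x_0^jx_1^j\,|\,x_0^{j'}x_0^{j''}$. Thus $T'$ induces all these quartets.

Add the leaves of the sequence one by one. Each quartet of consecutive terms forces the new leaf to be attached to the terminal edge of the previous one. So $T'$ and $T[\tau]$ agree on the union of any two arms. In particular, each other arm meets the span of arm $j$ in $T'$ at a single point of the terminal path of $x_0^j$. By the second family of quartets, this point is the same for all of them. Hence $T'=T[\tau']$ for some $\tau'$.

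\emph{The tree $\tau$.} Modulo $L$, the increment on the spine edge $v_{k-1}v_k$ equals $X_{x_k}-X_{x_{k-1}}$. If this edge is in segment $i$, let $h_k$ be the element of $\{0,\pm(g+s_il)\}$ in that class modulo $L$, or $0$ if there is none. By (\ref{inj}), $h_k$ is well defined, and it is the true increment unless the edge has two or more jumps. For the $j$-th arm put
\[Y_j=X_{z^j}-\sum_kh_k^j .\]
This is a function of the leaves of that arm, and adding an element of $H$ to all of them adds it to $Y_j$. The number of jumps on a spine edge is Poisson with mean $2\kappa$. So, except with probability $2\kappa^2dN=4m^{-2}$, $Y_j$ is the state at $v_0^j$ plus the increment on the edge of $z^j$.

If $\tau'\neq\tau$, we may number the arms so that $\tau$ induces $12\,|\,34$ and $\tau'$ induces $13\,|\,24$. Take $\chi$ with $\chi(l)\neq1$. The functions $f=\chi(Y_1-Y_3)$ and $f'=\chi(Y_4-Y_2)$ must satisfy (\ref{edge}). But up to $O(m^{-2})$ the left side of (\ref{edge}) is again of the form (\ref{cov}), now with $\Lambda_{\rm in}\leq e^{-1/m}$ and $\Lambda_{\rm out}\geq e^{-1-16\kappa-4\theta}$. It is therefore $\Omega(1/m)$, a contradiction.
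\end{proof}

The last invariant in this proof depends on $s$. We now show that without $s$ the sites reveal nothing usable about $\tau$.

\begin{lem}\label{simulate}
There is a randomized polynomial time map $F_\tau$, independent of $s$, from $m$ pairs in $\FF_p^d\times\FF_p$ to a site, such that:
\begin{itemize}
\item[(a)] on independent noisy parity samples for $s$, its output is within $e^{-\Omega(m)}$ of $P_{\tau,s}$;
\item[(b)] on independent uniform pairs, its output has a distribution $P_0$ that does not depend on $\tau$ and is invariant under adding $l$ at any one leaf.
\end{itemize}
\end{lem}

\begin{proof}
Run the process on $\tau$ to obtain the states at the vertices $v_0^j$. Each arm is then generated from its state $y$ at $v_0$ and one pair $(a,b)$. Draw integers $n_1,\dots,n_{dN}$, each the difference of two independent Poisson variables of mean $\kappa$, conditioned on their sum over the $i$-th segment being $a_i$ modulo $p$ for every $i$. Output
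\[X_{x_k}=y+(n_1+\dots+n_k)g+u_k,\qquad X_z=y+(n_1+\dots+n_{dN})g+bl,\]
where the $u_k$ are independent and uniform in $L$.

Without conditioning, the sum over a segment is the difference of two Poisson variables of mean $N\kappa=m$. Its Fourier coefficients modulo $p$ are $\exp(-2m(1-\cos(2\pi r/p)))$, so it is within $e^{-\Omega(m)}$ of uniform. Hence the conditioning can be done by rejection sampling, stopped after $m$ trials. For uniform $a$, the $n_k$ are jointly within $e^{-\Omega(m)}$ of independent unconditioned variables.

Under $P_{\tau,s}$, the $k$-th spine edge adds $n_k(g+s_il)$, where $i$ is its segment. Thus $X_z=y+(\sum n_k)g+(\langle a,s\rangle+\nu)l$, where $a$ is the vector of segment sums modulo $p$ and $\nu$ is distributed as the noise of a parity sample. The edge of $x_k$ adds a uniform element of $L$ except with probability $e^{-m}$, and this absorbs the multiples of $l$. This proves (a).

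In case (b), every leaf receives an independent uniform element of $L$. So the output depends on the states at the $v_0^j$ only modulo $L$. Their law modulo $L$ does not depend on $\tau$, because the increments on the interior edges of $\tau$ lie in $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hard}]
We begin with the orthogonality argument for parities of \cite{Ke}. Let $U$ be the uniform law on $m$ pairs $(a^j,b^j)$, and let $U_s$ be the law of $m$ noisy parity samples. With $\omega$ a primitive $p$-th root of unity,
\[\frac{U_s}{U}-1=\sum_{0\neq r\in\FF_p^m}c_r\,\omega^{\sum_jr_j(b^j-\langle a^j,s\rangle)},\qquad|c_r|\leq1 .\]
Different pairs $(r,s)$ with $r\neq0$ give different characters. So these functions are orthogonal for different $s$, and each has squared norm at most $p^m$. By Bessel's inequality, every function $\varphi$ bounded by $1$ satisfies
\[\sum_s|\EE_{U_s}\varphi-\EE_U\varphi|^2\leq p^m .\]
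There are $p^{2m}$ vectors $s$, so the difference exceeds $p^{-m/4}$ for at most a fraction $p^{-m/2}$ of them. Given a function $f$ of a site bounded by $1$, take for $\varphi$ the average of $f\circ F_\tau$ over the randomness of $F_\tau$. By Lemma \ref{simulate},
\begin{equation}\label{sq}
|\EE_{P_{\tau,s}}f-\EE_{P_0}f|\leq e^{-\Omega(m)}
\end{equation}
for all but a fraction $p^{-m/2}$ of the $s$.

Fix $\tau\neq\tau'$. For any $e^{o(m)}$ functions, some $s$ satisfies (\ref{sq}) for all of them and for both trees. Notice that $n^{1/8}\log n=o(m)$. Taking the indicators of all patterns on at most $n^{1/8}$ leaves, and summing over the patterns of each marginal, we get (i). For (ii), answer each query with its expectation under $P_0$. For a suitable $s$ these answers are valid for both $P_{\tau,s}$ and $P_{\tau',s}$, so the method fails on one of them.

For (iii), let $\theta$ be given by ${\rm LPN}(p)$ and suppose that there is such an algorithm. Choose $\tau$ uniformly, turn the given pairs into sites with $F_\tau$, and accept if the algorithm returns $T[\tau]$. Only polynomially many sites are used. On noisy parity samples we therefore accept with probability at least $2/3-o(1)$. On uniform pairs the sites are independent of $\tau$, and we accept with probability at most $1/(2m-5)!!$. This contradicts ${\rm LPN}(p)$.
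\end{proof}

\subsection{Nonsingular phylogenies}
We now answer the question of \cite{MR} quoted in the introduction.

\begin{cor}\label{det}
Assume ${\rm LPN}(2)$, and let $\beta(n)>0$ be computable in polynomial time and tend to $0$. Consider the trees under the Kimura 3-parameter model in which every transition matrix has determinant between $\beta(n)$ and $1-1/n$. For some constant $\varepsilon>0$, no polynomial time algorithm finds from independent sites, with probability $2/3$, a Markov process on a tree whose distribution is within $\varepsilon$ of the true one. This holds even if the topology is given.
\end{cor}

\begin{proof}
Take $H=\ZZ_2\times\ZZ_2$ and fix $\tau$. Replace the edge of each leaf $x_k^j$ by a path of $m$ edges with rate matrix $Q_L$. To each new vertex attach, by an edge, a complete binary tree of depth $h=\lceil\log_2m\rceil$. The number $n$ of leaves is now of order $m^9$. On the attaching edges and the new binary trees, use the Jukes-Cantor matrix that copies the state with probability $\rho=(2\beta(n))^{1/3}$ and draws it uniformly otherwise. The determinants that occur are $e^{-8\kappa}$, $e^{-2/m}$, $e^{-2\theta}$, $e^{-2}$ and $2\beta(n)$. They are in the required range for $m$ large.

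The old leaves still have distribution $P_{\tau,s}$. The probability that the state of some attaching vertex is copied all the way to a new leaf is at most $n\rho^h$, which is smaller than any power of $1/m$. Up to this error, the new leaves are independent of the old ones and have a known distribution. So Lemma \ref{simulate} extends to the new distribution $P$, with an error smaller than any power of $1/m$. On uniform pairs, the output remains invariant under the involution $x\mapsto x^*$ that adds $l$ at the leaf $z^1$.

Let $\chi(l)=-1$. As in Proposition \ref{resolved}, $\EE_P\,\chi(Y_1-Y_2)\geq c$ for a constant $c>0$. The involution changes the sign of this function, so $\|P-P^*\|\geq c$. Suppose that an algorithm returns $\widehat P$ within $\varepsilon=c/8$ of $P$, and put $A=\{x:\widehat P(x)>\widehat P(x^*)\}$. Membership in $A$ is decided in polynomial time by the usual recursion on the tree, and
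\[P(A)-P(A^*)\geq\|\widehat P-\widehat P^*\|-2\varepsilon\geq c-4\varepsilon=c/2 .\]
For sites made from uniform pairs, the corresponding difference is zero for every $A$. Estimating it from fresh sites distinguishes the two cases, contrary to ${\rm LPN}(2)$.
\end{proof}

\section{Examples}

In this section we apply the results to the usual models. For DNA, $B=\{\mathtt A,\mathtt C,\mathtt G,\mathtt T\}$, with purines $\mathtt R=\{\mathtt A,\mathtt G\}$ and pyrimidines $\mathtt Y=\{\mathtt C,\mathtt T\}$.

\subsection{Jukes-Cantor model}
Take $\HH=\{B\}$ and the single matrix with $Q(x,y)=\pi(y)$ for $x\neq y$. This is a nested model for any number of states and any $\pi$. The Jukes-Cantor model is the case of uniform $\pi$.

\subsection{Tamura-Nei model}
Here the rate from $x$ to $y$ on an edge is $t_B\pi(y)$ for a transversion, $t_{\mathtt R}\pi(y)$ between purines and $t_{\mathtt Y}\pi(y)$ between pyrimidines. This is the nested model with $\HH=\{B,\mathtt R,\mathtt Y\}$. Theorem \ref{easy} applies with three free parameters on each edge. The algorithm builds three forests, from the distances $t_B$, $t_B+t_{\mathtt R}$ and $t_B+t_{\mathtt Y}$.

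\subsection{HKY and Kimura 2-parameter models}
The HKY model is given by the condition $t_{\mathtt R}=t_{\mathtt Y}$ on every edge, and the Kimura 2-parameter model is its case of uniform $\pi$. The partitions and the weights of the nodes $\mathtt R$ and $\mathtt Y$ then coincide. In the proof of Theorem \ref{easy} we use the estimates of $\mathtt R$, and the same edges of $\widehat T$, for both nodes. The output satisfies $t_{\mathtt R}=t_{\mathtt Y}$, so Theorem \ref{easy} and Corollary \ref{tractable} hold within these two models.

\subsection{Group-based models}
If $H$ has prime order, the distinct matrices $Q_h$ are irreducible, commute and are linearly independent. So the model is nested. With $\mathtt A,\mathtt C,\mathtt G,\mathtt T$ numbered $0,1,2,3$, the model of $\ZZ_4$ is the Kimura 2-parameter model. All other groups are covered by Theorem \ref{hard}. This completes the proof of the theorem in the introduction, and gives the following classification.

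\begin{cor}
Assume ${\rm LPN}(p)$ for the primes $p$ dividing $|H|$. The group-based model of $H$ is tractable if and only if $|H|$ is prime or $H\cong\ZZ_4$.
\end{cor}

The exception of $\ZZ_4$ has a simple explanation. The steps $1$ and $-1$ are different but agree modulo $2$, so (\ref{inj}) fails. In biological terms, each transversion erases the information that the arms of section 5 would have to transport.

\subsection{Kimura 3-parameter model}
This is the model of $\ZZ_2\times\ZZ_2$. We may take for $l$ the transition and for $g$, $g+l$ the two types of transversion. The leaves $x_k$ are saturated by transitions, and show only whether $v_k$ is a purine or a pyrimidine. The vector $s$ tells which type of transversion acts on each segment. Since $p=2$, Theorem \ref{hard} needs only the standard binary assumption.

\subsection{Strand symmetric and general Markov models}
Both contain the Kimura 3-parameter model. Hence Corollary \ref{det} applies to them as well.

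\begin{rem}
The negative results are about the worst case, and their examples have very unequal rates on some edges. The positive results are for continuous time and known $\pi$; we do not claim them for the algebraic versions of the models, in which every equivariant Markov matrix is allowed. We have not tried to optimize any exponent.
\end{rem}

\end{document}
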